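# On negative curves of bounded degree in fibred surfaces, with applications to bounded negativity and to Vojta's inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Bounded Negativity Conjecture for the curves of bounded degree over the base of any fibration of a complex projective surface. We also describe these curves: all but finitely many of the negative ones are preimages of curves in genus one fibrations. On a product of curves or a Kodaira fibration they are finite in number. This is deduced from a gap theorem for self-intersection numbers, which strictly improves Vojta's inequality over function fields. The gap theorem rests on a convergence result for rescaled currents of integration.

## 1. Introduction

The Bounded Negativity Conjecture predicts that on a smooth complex projective surface the self-intersections of reduced irreducible curves are bounded below. Shimura curves were once candidates for a counterexample. They were ruled out in [BHK] for compact quotients of the bidisc, and by Koziarz–Maubon [KM] and Möller–Toledo [MT] in general. The conjecture also holds for curves of bounded geometric genus, by Hao [H].

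The standard counterexample in characteristic $p$ suggests another candidate. The graphs of the powers of Frobenius on $Z\times Z$ are arbitrarily negative when $g(Z)\ge2$, and they have degree one over one factor. Can curves of bounded degree over the base of a fibration behave in this way over $\mathbb C$? In degree one they cannot, by the Mordell conjecture for function fields. From degree two on, the genus is unbounded. The best estimate we know of in the literature is then $C^2\geq-\varepsilon\, H\cdot C-c_\varepsilon$ with $H$ ample, which follows from the height inequality of McQuillan and Yamanoi [G, Y]. We answer the question in all degrees.

Throughout, surfaces are smooth, complex and projective, and curves are reduced and irreducible. A *fibration* $u:X\to B$ is a surjective morphism with connected fibres from a surface to a smooth curve. We write $F$ for the class of a fibre and call $C\cdot F$ the *degree* of a curve $C$.

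An *elliptic quotient* of $u$ is a dominant rational map $q:X\dashrightarrow X_0$ over $B$, where $X_0\to B$ is a fibration with general fibre of genus one. A curve $C$ of positive degree *comes from* $q$ if $C\dashrightarrow q(C)$ has degree $\deg q$, that is, if $C$ contains the whole fibre of $q$ through its general point. This forces $\deg q\le C\cdot F$.

**Theorem 1.1.** *Let $u:X\to B$ be a fibration and let $d\geq1$.*

1. *The self-intersections of the curves of degree at most $d$ are bounded below.*
2. *All but finitely many of the negative curves of degree at most $d$ come from elliptic quotients. In particular they are finite in number if the very general fibre has no nonconstant map of degree at most $d$ to an elliptic curve.*
3. *If $u$ is smooth, there are only finitely many negative curves of degree at most $d$.*

The third assertion covers Kodaira fibrations and products of curves. For the latter it gives a finiteness statement like that of [KM], with a bound on one degree in place of the assumption that the curves are totally geodesic. The theorem follows from a statement about all curves of small self-intersection.

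**Theorem 1.2.** *Let $u:X\to B$ be a fibration and $H$ an ample divisor. Let $(C_j)$ be a sequence of curves of the same degree $d\geq1$ such that*
$$H\cdot C_j\to\infty\qquad\text{and}\qquad\limsup_j \frac{C_j^2}{H\cdot C_j}\le0 .$$
*Then infinitely many of the $C_j$ come from one and the same elliptic quotient.*

**Remark 1.3.** Elliptic quotients cannot be left out. Let $X_0$ be a relatively minimal elliptic surface with $\chi(\mathcal O_{X_0})>0$ and infinitely many sections. Let $X\to X_0$ be a double cover branched along a smooth ample curve. The fibres of $X$ have genus at least two, and the preimages of the sections give infinitely many negative curves of degree at most two.

**Remark 1.4.** We do not prove the Bounded Negativity Conjecture itself. Our bounds depend on $d$ and are not effective. What we show is that in any counterexample the degree tends to infinity over every fibration of the surface.

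Curves of degree $d$ are the points of degree $d$ of the generic fibre. In this language $K_X\cdot C$ is a height and $2p_a(C)-2$ is an arithmetic discriminant, up to normalization. Vojta's inequality reads $(1-\varepsilon)K_X\cdot C\le 2p_a(C)-2+O(1)$ in bounded degree. It is proved over number fields in [V], and follows from [G, Y] over function fields. In the latter case Theorem 1.2 replaces the loss $\varepsilon$ by a gain, away from elliptic quotients.

**Corollary 1.5.** *Given $u$, $H$ and $d$, there are $c,c'>0$ such that every curve of degree at most $d$ which does not come from an elliptic quotient satisfies*
$$C^2\ge c\,H\cdot C-c'\qquad\text{and}\qquad(1+c)\,K_X\cdot C\le 2p_a(C)-2+c' .$$

For $d=1$ and fibres of genus at least two, this is the boundedness of heights of sections which underlies the theorems of Manin–Grauert and de Franchis.

There is also a consequence in higher dimension. As in [KM], a divisor is *exceptional* if it can be contracted to a point by a bimeromorphic morphism which is an isomorphism elsewhere.

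**Corollary 1.6.** *Let $u:X\to B$ be a surjective morphism of projective manifolds. Assume that its very general fibre is a connected curve with no nonconstant map of degree at most $d$ to an elliptic curve. Then only finitely many exceptional prime divisors dominate $B$ with degree at most $d$.*

As in [KM], the proof confronts negativity with a limit of currents of integration. Here the limit is a union of fibres and yields no contradiction by itself, so we go to the next order. After the base is magnified by about $(H\cdot C_j)^{1/2}$, the curves converge to closed leaves of a linear foliation on $\mathbb C\times X_s$. Such leaves exist only when the fibre $X_s$ covers an elliptic curve.

The use of the Hodge index theorem goes back to Mumford's gap principle. Rescaling sections of large height to linear entire curves is an idea of Xie and Yuan [XY]. Our last step is related to the use of arithmetic discriminants by Song and Tucker [ST].

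## 2. Preliminary results

Let $u:X\to B$ be a fibration. We remove from $B$ a nonempty finite set containing the critical values, so as to get a hyperbolic curve $B^\circ$. We set $X^\circ=u^{-1}(B^\circ)$ and $X_s=u^{-1}(s)$. We fix an area form $\omega_B$ on $B$, and a Kähler form $\kappa$ on $X$ whose class is proportional to $H$ and satisfies $\kappa\cdot F=1$. For a $(1,0)$-form $\alpha$ we write $|\alpha|^2=i\alpha\wedge\bar\alpha$.

**Fact 2.1.** *Let $C$ be a curve of degree $d\ge1$.*

1. *We have $0\le C\cdot\Gamma\le d$ for every component $\Gamma$ of a fibre, and $C$ has multiplicity at most $d$ at every point.*
2. *If the general fibre has genus one, $|K_X\cdot C|$ is bounded in terms of $u$ and $d$.*
3. *If it has genus at least two, there are $m,m'>0$, independent of $C$, such that $mK_X\cdot C\ge H\cdot C-m'd$ with finitely many exceptions.*

*Proof.* The first assertion follows from $C\cdot F=d$. In case (2), $K_X$ is trivial on the generic fibre, so it is equivalent to a divisor supported in fibres. In case (3), $mK_X-H$ is effective on the generic fibre for $m$ large, so some $mK_X-H+m'F$ is effective. ∎

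**Fact 2.2.** *Let $(C_j)$ be curves of degree $d$ with $h_j=\int_{C_j}\kappa\to\infty$. After passing to a subsequence, there is a positive measure $\nu$ on $B^\circ$, of mass at most $1$, such that for every smooth $2$-form $\beta$ with compact support in $X^\circ$,*
$$\frac1{h_j}\int_{C_j}\beta\longrightarrow\int_{B^\circ}\Big(\int_{X_s}\beta\Big)\,d\nu(s).$$

*Proof.* Let $T$ be a limit of the currents $[C_j]/h_j$. It is closed and positive, of mass $1$, and $T\wedge u^*\omega_B=0$. In local coordinates $(s,x)$ on $X^\circ$, positivity then forces $T=\tau|ds|^2$ for a measure $\tau$. Closedness says that $\tau$ is independent of $x$. The fibres are connected, so $T=u^*\nu$ on $X^\circ$. ∎

Let $V=R^1u_*\mathbb R$ on $B^\circ$. We represent the elements of $V_s$ by harmonic $1$-forms on $X_s$, extended by zero on the $\kappa$-orthogonal of the fibre. A smooth $V$-valued $1$-form $\xi$ on $B^\circ$ then defines a real $2$-form on $X^\circ$. In a local coordinate $s$ it reads
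$$\hat\xi=i\,(\omega\wedge d\bar s+ds\wedge\bar\omega)+(\omega'\wedge ds+\bar\omega'\wedge d\bar s),$$
where $\omega$ and $\omega'$ are $(1,0)$-forms which are holomorphic on each fibre. Only the first term contributes to integrals over curves. We say that $\xi$ has *type $(1,1)$* if $\omega'=0$. Set
$$N(s)=\int_{X_s}|\omega|^2,\qquad N'(s)=\int_{X_s}|\omega'|^2,\qquad\|\xi\|^2=2\int_{B^\circ}(N+N')\,|ds|^2 .$$
The form $N|ds|^2$ does not depend on the coordinate, and $\|\xi\|$ is the $L^2$ norm for the Hodge metric, up to a constant factor.

Suppose that $\xi$ is closed and has compact support. Then $d\hat\xi=\theta\wedge u^*\omega_B$, where $\theta$ is exact along the fibres. Hence $\hat\xi+f\,u^*\omega_B$ is closed for some smooth function $f$ with compact support in $X^\circ$. Its class $[\xi]\in H^2(X,\mathbb R)$ is well defined modulo $\mathbb RF$ and is orthogonal to $F$. Moreover
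$$[\xi]^2=\int_X\hat\xi\wedge\hat\xi=2\int_{B^\circ}(N'-N)\,|ds|^2. \tag{1}$$

**Fact 2.3** (Zucker). *Let $e\in H^{1,1}(X,\mathbb R)$ be orthogonal to all components of all fibres. There is a real analytic $V$-valued $1$-form $\xi$ of type $(1,1)$ which is the $L^2$ limit of closed, compactly supported forms $\xi^k$ with $[\xi^k]=e$ modulo $\mathbb RF$. If $\xi$ takes its values in a sub-variation of Hodge structure $V_0\subset V$, the $\xi^k$ may be chosen with values in $V_0$.*

*Proof.* Let $\iota:B^\circ\to B$ be the inclusion. By the Leray spectral sequence and the local invariant cycle theorem, the classes orthogonal to all fibre components, taken modulo $\mathbb RF$, form $H^1(B,\iota_*V)$. This group is a quotient of $H^1_c(B^\circ,V)$. By [Z, §§7 and 15], it is isomorphic, as a Hodge structure, to the space of $L^2$ harmonic $V$-valued $1$-forms for the Poincaré metric.

Let $\xi^0$ be a compactly supported representative of $e$ and let $\xi$ be its harmonic projection. Then $\xi$ has type $(1,1)$, and it is real analytic by elliptic regularity. By the $L^2$ Hodge decomposition, $\xi^0-\xi$ is a limit of forms $dg_k$ with $g_k$ smooth and compactly supported. Take $\xi^k=\xi^0-dg_k$.

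For the last assertion, apply to $\xi^k$ the orthogonal projection $V\to V_0$. It is flat and it fixes $\xi$, so it does not change the class. ∎

**Fact 2.4.** *Let $\omega\neq0$ be a holomorphic $1$-form on a compact Riemann surface $Z$, and let $w$ be the coordinate on $\mathbb C$. Suppose that $dw+\omega$ vanishes on an irreducible closed analytic curve $\mathcal D\subset\mathbb C\times Z$. Then the plane of $H^1(Z,\mathbb R)$ spanned by $\operatorname{Re}\omega$ and $\operatorname{Im}\omega$ is defined over $\mathbb Q$.*

*Proof.* The curve $\mathcal D$ contains a piece of a leaf $w=c-\int^z\omega$. By analytic continuation it contains the whole leaf. This leaf meets $\mathbb C\times\{z\}$ in a coset of the group $\Lambda$ of periods of $\omega$. Since $\mathcal D\ne\mathbb C\times\{z\}$, the group $\Lambda$ is discrete. The periods of a nonzero holomorphic form do not lie on a real line, so $\Lambda$ is a lattice. The plane is the pull-back of $H^1(\mathbb C/\Lambda,\mathbb R)$ by the integral of $\omega$. ∎

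**Fact 2.5.** *Let $V_0\subset V$ be a sub-variation of rank two defined over $\mathbb Q$. There is an elliptic quotient $q:X\dashrightarrow X_0$ which, over the regular values of $u$, is a finite morphism onto a smooth family of genus one curves. On each smooth fibre, $q$ is surjective on fundamental groups, and $q^*H^1=V_0$.*

*Proof.* The variation $V_0$ extends over all regular values because $V$ does. By [D, 4.4.3], it corresponds to an elliptic quotient $J/A$ of the relative Jacobian $J$, with $A$ an abelian subscheme. Compose the Abel–Jacobi map to $\operatorname{Pic}^1$ with $\operatorname{Pic}^1\to\operatorname{Pic}^1/A$, and compactify. Surjectivity on fundamental groups holds because $A$ has connected fibres. ∎

**Fact 2.6.** *Let $q:Z\to E$ be a map of degree $k$ from a compact Riemann surface onto a curve of genus one, surjective on fundamental groups. Let $0<l<k$. Then every component of the branched cover of $E$ parametrizing the $l$-element subsets of the fibres of $q$ has genus at least two.*

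*Proof.* Let $E^*$ be the complement of the branch points and let $Z^*$ be its preimage. Let $\mathcal N$ be the kernel of $\pi_1(E^*)\to\pi_1(E)$. By assumption $\mathcal N\cdot\pi_1(Z^*)=\pi_1(E^*)$, so $\mathcal N$ acts transitively on a fibre of $q$. A component of genus one would be unramified over $E$. It would give an $l$-element subset of the fibre invariant under $\mathcal N$, which is impossible. ∎

## 3. Proofs

### 3.1. The main ingredient

Let $\xi$ be a $V$-valued $1$-form of type $(1,1)$ and let $W\subset B^\circ$ be the open set where it does not vanish. For $t>0$ we define a semipositive $(1,1)$-form on $u^{-1}(W)$ by
$$\Theta_t=\frac{|\omega+tN\,ds|^2}{N}=\frac{|\omega|^2}{N}+t\,\hat\xi+t^2N|ds|^2. \tag{2}$$
Each term on the right is independent of the coordinate $s$. The next proposition says that curves of small self-intersection are almost tangent to the kernel of such a form.

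**Proposition 3.1.** *Let $(C_j)$ be as in Theorem 1.2 and set $h_j=\int_{C_j}\kappa$. After passing to a subsequence, there are numbers $t_j>0$ with $t_j^2\sim2h_j/d$, and a class $e\in H^{1,1}(X,\mathbb R)$ orthogonal to all fibre components with $e^2=-1$, such that:*

1. *$C_j^2=o(h_j)$, and $[C_j]=h_jF+d\,t_j\,e+o(t_j)$ in $H^2(X,\mathbb R)$;*
2. *if $\xi$ is attached to $e$ by Fact 2.3, then for every compact set $K\subset W$,*
$$\int_{C_j\cap u^{-1}(K)}\Theta_{t_j}=o(h_j).$$

*In particular, on a fibred surface no sequence of curves of bounded degree satisfies both $H\cdot C_j\to\infty$ and $\limsup C_j^2/(H\cdot C_j)<0$.*

*Proof.* The class $\kappa_0=[\kappa]-\frac12[\kappa]^2F$ satisfies $\kappa_0^2=0$ and $\kappa_0\cdot F=1$. Write
$$[C_j]=d\,\kappa_0+a_jF+e_j,\qquad e_j\cdot F=e_j\cdot\kappa_0=0 .$$
Then $a_j=h_j+O(1)$. By the Hodge index theorem, $e_j$ lies in a negative definite subspace. With $r_j=(-e_j^2)^{1/2}$ we have
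$$C_j^2=2d\,a_j-r_j^2 .$$
Adjunction gives $C_j^2\ge-2-K_X\cdot C_j$, so $r_j^2=O(h_j)$. In view of the hypothesis on $C_j^2$, we may pass to a subsequence for which Fact 2.2 holds and
$$\frac{r_j^2}{2d\,h_j}\to\rho\in[1,\infty),\qquad\frac{e_j}{r_j}\to e,\qquad e^2=-1 .$$
By Fact 2.1, $e$ is orthogonal to all fibre components. Let $\xi$ be given by Fact 2.3. Passing to the limit in (1) gives $\int N|ds|^2=\frac12$. We put $t_j=r_j/d$.

Fix a compact set $K\subset W$ and $\varepsilon>0$. Choose $\chi\in C_c^\infty(W)$ with $0\le\chi\le1$, equal to $1$ on $K$. If $\chi$ equals $1$ on a large enough compact set and $k$ is large, then
$$\zeta=\xi^k-\chi\xi\quad\text{satisfies}\quad\|\zeta\|\le\varepsilon .$$
We estimate the integral of $\chi\Theta_{t_j}$ over $C_j$ using the three terms of (2).

The form $\chi|\omega|^2/N$ has integral at most $1$ on each fibre. By Fact 2.2,
$$\limsup\frac1{h_j}\int_{C_j}\chi\frac{|\omega|^2}{N}\le1. \tag{3}$$
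Since $C_j$ has degree $d$,
$$\frac{t_j^2}{h_j}\int_{C_j}\chi N|ds|^2\le\frac{t_j^2\,d}{2h_j}\longrightarrow\rho. \tag{4}$$

For the middle term we write $\chi\hat\xi=\hat\xi^k-\hat\zeta$. Up to a bounded multiple of $u^*\omega_B$, the form $\hat\xi^k$ is closed and represents $e$. Hence $\int_{C_j}\hat\xi^k=C_j\cdot e+O(1)=-r_j+o(r_j)$, and
$$\frac{t_j}{h_j}\int_{C_j}\hat\xi^k\longrightarrow-2\rho. \tag{5}$$

Let $\omega_\zeta$ and $N_\zeta$ be the quantities $\omega$ and $N$ attached to $\zeta$. Since $\int N_\zeta|ds|^2\le\varepsilon^2/2$, there is a smooth positive area form $M|ds|^2$ on $B^\circ$ with $M\ge N_\zeta$ and total mass at most $\varepsilon^2$. Expanding $|\omega_\zeta\pm\tau M\,ds|^2\geq0$ shows that on any curve, and for any $\tau>0$,
$$\pm\hat\zeta\le\frac{|\omega_\zeta|^2}{\tau M}+\tau M|ds|^2 .$$
The form $|\omega_\zeta|^2/M$ has compact support in $X^\circ$ and integral at most $1$ on each fibre. So Fact 2.2 gives
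$$\Big|\int_{C_j}\hat\zeta\Big|\le\frac{(1+o(1))\,h_j}{\tau}+\tau\,d\,\varepsilon^2,$$
where the $o(1)$ does not depend on $\tau$. Taking $\tau=\varepsilon^{-1}(h_j/d)^{1/2}$, we get
$$\limsup\frac{t_j}{h_j}\Big|\int_{C_j}\hat\zeta\Big|\le2\varepsilon\sqrt{2\rho}. \tag{6}$$

We add (3), (4), (5) and (6), and let $\varepsilon$ tend to $0$. As $\Theta_{t_j}$ is semipositive,
$$0\le\limsup\frac1{h_j}\int_{C_j\cap u^{-1}(K)}\Theta_{t_j}\le1-\rho .$$
Since $\rho\ge1$, it follows that $\rho=1$ and that the limit is zero. This proves (1) and (2). The last assertion follows from (1), after passing to a subsequence of constant degree. ∎

### 3.2. Proof of Theorem 1.2

We pass to the subsequence given by Proposition 3.1 and keep its notation. For $s\in W$, let $\Pi_s\subset V_s$ be the plane spanned by the real and imaginary parts of $\omega|_{X_s}$. It is the image of $\xi$ at $s$.

**Step 1: the planes $\Pi_s$ are rational.** Let $U$ be a coordinate disc whose closure lies in a larger coordinate disc of $W$. Let $m_j$ and $n_j$ be the measures on $U$ obtained by pushing forward $\kappa|_{C_j}$ and $\Theta_{t_j}|_{C_j}$. Then $m_j(U)=O(t_j^2)$ and $n_j(U)=o(t_j^2)$. Writing $D(s,r)$ for the disc of centre $s$ and radius $r$, set
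$$f_j(s)=\sum_{R\ge1}2^{-R}m_j\big(D(s,R/t_j)\big),\qquad g_j(s)=\sum_{R\ge1}2^{-R}n_j\big(D(s,R/t_j)\big).$$
By Fubini's theorem, $(f_j)$ is bounded in $L^1(U)$ and $g_j\to0$ in $L^1(U)$. Along a subsequence, $g_j\to0$ almost everywhere. Along this subsequence $\liminf f_j<\infty$ almost everywhere, by Fatou's lemma.

Fix a point $s_0$ with both properties. For the rest of this step we use a further subsequence along which $f_j(s_0)$ is bounded. Consider the analytic curves
$$\hat C_j=\{(w,x)\in\mathbb C\times C_j:\ u(x)=s_0+w/t_j\}.$$
For each $R$ and for $j$ large, $\hat C_j$ is defined and closed in $\{|w|<R\}\times X$. Its area there, for the form $|dw|^2+\kappa$, is at most $2\pi R^2d+2^Rf_j(s_0)$.

By Bishop's compactness theorem [C, §16], a subsequence of the $\hat C_j$ converges as currents to a positive holomorphic $1$-chain $\mathcal D$ in $\mathbb C\times X$. This chain is supported in $\mathbb C\times X_{s_0}$. It is not zero, because its push-forward to $\mathbb C$ is $d\,[\mathbb C]$.

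On $\hat C_j$ we have $t_j\,ds=dw$. So $\Theta_{t_j}$ restricts to $|\omega+N\,dw|^2/N$, which is a fixed smooth form on $\mathbb C\times u^{-1}(U)$. Its integral over $\hat C_j\cap\{|w|<R\}$ is at most $2^Rg_j(s_0)$, which tends to $0$. Hence $\omega|_{X_{s_0}}+N(s_0)\,dw$ vanishes on every component of $\mathcal D$. By Fact 2.4, $\Pi_{s_0}$ is defined over $\mathbb Q$. This holds for almost every $s_0\in U$.

**Step 2: the elliptic quotient.** Trivialize $V$ on the universal cover of $B^\circ$. There are only countably many rational planes, so one of them, $\Pi$, contains the image of $\xi$ on a set of positive measure. As $\xi$ is real analytic, it takes its values in $\Pi$ everywhere.

Over $W$ the image of $\xi$ is exactly $\Pi$. Therefore $\Pi$ is invariant under monodromy and defines a rational local subsystem $V_0\subset V$ of rank two. It is a Hodge substructure at the points of $W$, and everywhere by continuity, since $W$ is dense.

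Let $q:X\dashrightarrow X_0$ be given by Fact 2.5 and let $k=\deg q$. We blow up points outside $X^\circ$ so that $q$ becomes a morphism, and we replace the $C_j$ by their strict transforms. By Fact 2.1 their classes change by bounded amounts, so Proposition 3.1(1) remains true. By the last assertion of Fact 2.3, $e$ belongs to $q^*H^2(X_0,\mathbb R)$, and so does $F$.

Let $G_j=q(C_j)$ and write $q_*C_j=k_jG_j$, with $1\le k_j\le k$. The operator $p=\frac1kq^*q_*$ is the orthogonal projection onto $q^*H^2(X_0,\mathbb R)$. It fixes $e$ and $F$, so $(1-p)[C_j]=o(t_j)$. Consequently
$$\frac{k_j^2}{k}\,G_j^2=(p[C_j])^2=C_j^2-\big((1-p)[C_j]\big)^2=o(h_j).$$
The curve $G_j$ has degree at most $d$. By Fact 2.1(2) and adjunction,
$$p_a(G_j)=o(h_j). \tag{7}$$
If $A$ is ample on $X_0$, then
$$k_j\,A\cdot G_j=q^*A\cdot C_j\sim(q^*A\cdot F)\,h_j,\qquad q^*A\cdot F>0. \tag{8}$$

**Step 3: $k_j=k$ for $j$ large.** Suppose instead that $k_j=l<k$ for infinitely many $j$. Let $X_0^*\subset X_0$ be a dense Zariski open set over which $q$ is finite and étale. By (8), $G_j$ meets $X_0^*$ for $j$ large.

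Consider the finite étale cover of $X_0^*$ parametrizing the $l$-element subsets of the fibres of $q$. The map $y\mapsto C_j\cap q^{-1}(y)$ lifts a dense open subset of $G_j$ to this cover. Some connected component contains infinitely many of these lifts. Choose a smooth projective compactification $Y$ of it with a morphism $\varphi:Y\to X_0$, and let $\tilde G_j\subset Y$ be the closures of the lifts.

Let $Y\to B'$ be the Stein factorization of $Y\to B$. By Fact 2.6 its general fibre has genus at least two. The curves $\tilde G_j$ have degree at most $d$ over $B'$. The morphism $\tilde G_j\to G_j$ is finite and birational, so by (7)
$$p_a(\tilde G_j)\le p_a(G_j)=o(h_j).$$
Let $A_Y$ be ample on $Y$. Some multiple of $A_Y$ exceeds $\varphi^*A$ by an ample class, so (8) gives $h_j=O(A_Y\cdot\tilde G_j)$. Adjunction and Fact 2.1(3) now yield
$$\tilde G_j^2=2p_a(\tilde G_j)-2-K_Y\cdot\tilde G_j\le-\Big(\frac1m+o(1)\Big)A_Y\cdot\tilde G_j .$$
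This contradicts the last assertion of Proposition 3.1, applied to $Y\to B'$. Hence $k_j=k$ for $j$ large, which means that $C_j$ comes from $q$. ∎

### 3.3. Proof of Theorem 1.1

Only finitely many negative curves lie in fibres. Distinct negative curves have distinct numerical classes, and only finitely many classes of curves have bounded intersection with $H$. So any infinite set of negative curves of degree at most $d$ contains a sequence satisfying the assumptions of Theorem 1.2. This proves (2).

To prove (1), suppose that $C_j^2\to-\infty$. We may assume that all the $C_j$ come from one elliptic quotient $q$, of degree $k$. Blowing up does not increase self-intersections, so we may assume that $q$ is a morphism. Then
$$q^*G_j=C_j+R_j,$$
where $G_j=q(C_j)$ and $R_j$ is supported on the curves contracted by $q$.

The contracted curves lie in fibres and have a negative definite intersection matrix. For each such curve $\Gamma$ we have $R_j\cdot\Gamma=-C_j\cdot\Gamma\in[-d,0]$. Hence $R_j$ takes only finitely many values. By Fact 2.1(2), $G_j^2\ge-2-K_{X_0}\cdot G_j$ is bounded below. So $C_j^2=kG_j^2+R_j^2$ is bounded below, a contradiction.

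To prove (3), assume that $u$ is smooth and that there are infinitely many negative curves of degree at most $d$. The elliptic quotient produced in Step 2 is given by Fact 2.5. It is therefore a finite morphism onto a surface $X_0$ which is a smooth family of genus one curves. If $C$ comes from it, then $C=q^*G$ and $C^2=kG^2$. But $X_0$ is an elliptic surface with topological Euler number zero, and such a surface has no negative curve [BHK, Proposition 2.2]. This is a contradiction. ∎

### 3.4. Proofs of the corollaries

*Proof of Corollary 1.5.* If the first inequality fails for all $c$ and $c'$, there are curves $C_j$ of degree at most $d$, not coming from elliptic quotients, with $C_j^2<\frac1jH\cdot C_j-j$. Then $H\cdot C_j\to\infty$, and a subsequence contradicts Theorem 1.2.

Choose $a\geq1$ such that $aH-K_X$ is ample. The first inequality gives
$$\Big(1+\frac ca\Big)K_X\cdot C\le K_X\cdot C+C^2+c'=2p_a(C)-2+c'.$$
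It remains to replace $c$ by $c/a$. ∎

*Proof of Corollary 1.6.* Suppose that there is an infinite sequence $(D_j)$ of distinct such divisors. Let $B'\subset B$ be a very general complete intersection curve. By Bertini's theorem $X'=u^{-1}(B')$ is a smooth surface fibred over $B'$. Its very general fibre has no nonconstant map of degree at most $d$ to an elliptic curve.

Each $D_j\cap X'$ contains a curve $C_j$ of degree between $1$ and $d$. These curves are distinct, because the $D_j$ are pairwise disjoint over a very general point of $B$. The contraction of $D_j$ restricts to a bimeromorphic morphism on $X'$ which contracts $C_j$. Hence $C_j^2<0$ for all $j$, and this contradicts Theorem 1.1(2). ∎
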